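\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\op}{\operatorname}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\M}{\mathsf M}
\newcommand{\FM}{\mathrm F\mathsf M}
\newcommand{\FS}{\mathrm F^*}
\newcommand{\RFP}{\mathrm{RF}_+}
\newcommand{\RFPM}{\mathrm{RF}_+\mathsf M}
\newcommand{\cal}{\mathcal}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\core}{\op{core}}
\newcommand{\hull}{\op{hull}}
\newcommand{\diam}{\op{diam}}
\newcommand{\dist}{\op{dist}}
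\renewcommand{\Im}{\op{Im}}
\renewcommand{\Re}{\op{Re}}

\title[Horocycles and bending]{Horocycles in acylindrical hyperbolic 3-manifolds and the bending of the convex core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a geometrically finite acylindrical hyperbolic 3-manifold. We show that closures of horocycles in $\M$ obey a Ratner-type classification if and only if the bending lamination of the convex core is a multicurve. For arbitrary bending, we classify the orbit closures of all frames that recur away from the boundary of the core. We also construct convex cocompact acylindrical manifolds containing horocycle closures of every Hausdorff dimension in $[1,2]$. This extends a theorem of Kim--Lee, in which the boundary of the core is compact and totally geodesic, and answers their question for acylindrical manifolds.
\end{abstract}

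\maketitle

\section{Introduction}

Let $\M=\Ga\ba\H^3$ be a complete, oriented, non-elementary hyperbolic 3-manifold. A \emph{horocycle} $\chi\subset\M$ is the image of a horocycle of a geodesic plane in $\H^3$. If $\M$ has finite volume, the possible closures $\ov\chi$ are known from the work of Ratner \cite{Ra} and Shah \cite{Sh}. In infinite volume, they were determined when the limit set is a round Sierpi\'nski gasket: by McMullen--Mohammadi--Oh \cite{MMO1} for $\M$ convex cocompact, and by Kim--Lee \cite{KL} for $\M$ geometrically finite. For these manifolds $\partial\core(\M)$ is compact and totally geodesic, a property destroyed by every non-trivial quasiconformal deformation.

Kim and Lee asked whether there is a similar classification for all geometrically finite \emph{acylindrical} manifolds, that is, those whose compact core has incompressible boundary and contains only boundary-parallel essential cylinders. The answer depends on the bending lamination $\cal L$ of $\partial\core(\M)$. We call $\cal L$ a \emph{multicurve} if it is a finite, possibly empty, union of closed geodesics. We write $\M^*$ for the interior of $\core(\M)$.

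\begin{theorem}\label{thm.mnfd}
Let $\M$ be a geometrically finite acylindrical hyperbolic 3-manifold of infinite volume. Then $\cal L$ is a multicurve if and only if every horocycle $\chi\subset\M$ satisfies one of the following:
\begin{enumerate}
\item $\chi$ is closed.
\item $\ov\chi$ is a compact horosphere.
\item $\ov\chi$ is the closure of a surface parallel to a geodesic plane $P$ such that $P\cap\M^*$ is closed in $\M^*$.
\item $\ov\chi=\M$.
\end{enumerate}
\end{theorem}

Cusps of both ranks are allowed, and $P\cap \M^*$ may be empty. When the classification fails, it can fail badly, and this happens arbitrarily close to the manifolds of \cite{MMO1}.

\begin{theorem}\label{thm.fractal}
There is a convex cocompact hyperbolic 3-manifold with a round Sierpi\'nski limit set that has arbitrarily small quasiconformal deformations $\M$ with the following property: for every $d\in[1,2]$, some horocycle in $\M$ has a closure of Hausdorff dimension $d$.
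\end{theorem}

\subsection*{Horocycle flows on frame bundles}
Let $G=\op{PSL}_2(\C)$ and $H=\op{PSL}_2(\R)$. Viewing elements of $G$ as M\"obius maps, set
$$A=\{a_t:z\mapsto e^tz\},\quad U=\{u_s:z\mapsto z+s\},\quad V=\{v_s:z\mapsto z+is\}$$
with $s,t\in\R$, and $N=UV$. Horocycles are the projections of $U$-orbits in the frame bundle $\FM=\Ga\ba G$. Let $\La$ be the limit set of $\Ga$. For $g\in G$, put $g^+=g(\infty)$, $C_g=g\widehat\R$, and $\Ga_g=\Ga\cap gHg^{-1}$. A circle is \emph{separating} if both of its complementary disks meet $\La$. We set
$$\RFPM=\{[g]:g^+\in\La\},\qquad \FS=\{[g]:C_g\text{ is separating}\}.$$
Thus $\FS$ is the open set of frames whose plane meets $\M^*$. For $x=[g]$, let $\RFP(xH)$ be the set of frames $[gh]$, $h\in H$, for which $(gh)^+$ is a limit point of $\Ga_g$. The set of \emph{recurrent frames} is
$$\cal R=\{x\in\FM: xa_t\text{ has an accumulation point in }\FS\text{ as }t\to+\infty\}.$$
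It contains every frame whose forward geodesic ray accumulates in $\M^*$.

\begin{theorem}\label{thm.main}
Let $\M$ be as in Theorem \ref{thm.mnfd} and let $x=[g]\in\FM$. Suppose that $x\in\cal R$, or that $\cal L$ is a multicurve. Then one of the following holds:
\begin{enumerate}
\item $xU$ is closed.
\item $\ov{xU}=xN$, and this orbit is compact.
\item $\ov{xU}=\ov{\RFP(xvH)}\,v^{-1}$ for some $v\in V$ such that $\Ga_{gv}$ is non-elementary and $xvH\cap\FS$ is closed in $\FS$.
\item $\ov{xU}=\RFPM$.
\end{enumerate}
\end{theorem}

\begin{remark}
For a round Sierpi\'nski limit set, the set in (3) equals $xvHv^{-1}\cap\RFPM$ by \cite[Theorem 6.1, Proposition 6.4]{KL}, so we recover the main theorem of \cite{KL}. In general one has to take a closure in (3). Indeed, Zhang \cite{Zh} found an acylindrical manifold, bent along a multicurve, with a plane that is closed in $\M^*$ but not in $\M$. He observed that the closure of a horocycle dense in this plane is not a submanifold.
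\end{remark}

\subsection*{On the proof}
The arguments of \cite{MMO1} and \cite{KL} use the compact boundary planes, and the fact that every frame with both endpoints in $\La$ has a thick set of return times. Neither is available here.

We first refine the Cantor sets of \cite{MMO3} and \cite{BO} so that the associated geodesics stay in one compact subset of $\FS$. It follows that the $U$-orbit of a recurrent frame contains arbitrarily long stretches of thick returns, although these stretches may be sparse. We then use the relatively minimal sets of \cite{MMO2} to show that a non-dense orbit stays within a bounded distance of a closed plane along such stretches. This step is in the spirit of the avoidance arguments of Dani--Margulis \cite{DM} and Lee--Oh \cite{LO}. Finally, the planes obtained from different stretches must coincide.

For the negative results, we take a frame tangent to a non-closed leaf of $\cal L$. The returns of its horocycle are governed by how well the leaf is approximated, in bending measure, by boundary leaves. We prescribe this order of approximation. In a symmetric example, the orbit closure is then described by a semigroup. Semigroups also govern horocycle closures in $\mathbb Z$-covers of surfaces \cite{FLM}, and closures of fractional dimension were found on geometrically infinite surfaces in \cite{DFLM}.

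\subsection*{Geodesic planes}
Planes meeting $\M^*$ are closed or dense in $\M^*$ by \cite{MMO3} and \cite{BO}. Planes outside $\M^*$ were classified by Torkaman--Zhang \cite{TZ}. They discovered that multicurves behave differently from other bending laminations for that problem, and left the case of horocycles open.

\subsection*{Open questions}
If $\cal L$ is not a multicurve, we do not describe all orbit closures outside $\cal R$. We also do not treat manifolds that are acylindrical only relative to their cusps, such as those with an Apollonian limit set.

\subsection*{Structure of the paper}
\begin{itemize}
\item Sections \ref{sec.group} and \ref{sec.mnfd} contain notation and background.
\item Section \ref{sec.rec} establishes recurrence, and Section \ref{sec.closed} produces closed planes.
\item Section \ref{sec.R} treats recurrent frames.
\item Section \ref{sec.multi} treats the other frames when $\cal L$ is a multicurve.
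\item Section \ref{sec.irr} constructs the exceptional orbits.
\item The three theorems are deduced in Section \ref{sec.fin}.
\end{itemize}

\section{Subgroups of $\op{PSL}_2(\C)$ and circles}\label{sec.group}

We use the model $\H^3=\C\times\R_{>0}$, with the identity frame based at $(0,1)$. The basepoint projection $\pi:\FM\to\M$ is proper. Put $g^-=g(0)$, $A_\pm=\{a_{\pm t}:t\ge0\}$, and
$$b(s,r)=u_sa_{\log r}:z\mapsto s+rz\qquad(s\in\R,\ r>0).$$
The group $AV$ normalizes $U$, and $a_tv_\sigma a_{-t}=v_{e^t\sigma}$. The one-parameter subgroups of $AV$ are $V$ and the groups $vAv^{-1}$, $v\in V$.

To work \emph{in the chart of $g$} means to apply $g^{-1}$ to $\H^3\cup\widehat\C$. In this chart, $C_g=\widehat\R$ and the frame $gb(s,r)$ is based at $(s,r)$. The limit set becomes $\La_x=g^{-1}\La$, which depends only on $x=[g]$ and varies continuously with $x$.

For a real polynomial $q(s)=\alpha s^2+\beta s+\sigma$, set
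$$C(q)=\{z:\Im z=\alpha|z|^2+\beta\Re z+\sigma\},\qquad\|q\|=\max_{[-1,1]}|q|.$$
This gives coordinates on the space of circles near each horizontal line. In the chart of $g$, the constant polynomial $\sigma$ represents $C_{gv_\sigma}$. A circle with polynomial $q$ in the chart of $g$ has polynomial
\begin{equation}\label{eq.chart}
w\mapsto q(s+rw)/r\quad\text{in the chart of }gb(s,r).
\end{equation}
For $C$ near $C_g$, let $\delta(g,C)$ be the norm of the polynomial of $C$ in the chart of $g$.

\section{Acylindrical 3-manifolds}\label{sec.mnfd}

From now on, $\M$ is as in Theorem \ref{thm.mnfd}. Then $\Ga$ is Zariski dense. Every limit point is conical, apart from countably many parabolic points, and there is a compact subset of $\M$ to which all rays toward conical points return at arbitrarily large times.

\begin{lemma}[{\cite{Fe}, \cite{Da}; see \cite[Lemmas 5.1 and 6.3]{KL}}]\label{lem.known}
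Let $x=[g]\in\RFPM$.
\begin{enumerate}
\item If $g^+$ is conical, then $\ov{xN}=\RFPM$. Otherwise $xN$ is a torus or a properly embedded cylinder.
\item If $\Ga_g$ is non-elementary and $g^+$ is a conical limit point of $\Ga_g$, then $\ov{xU}=\ov{\RFP(xH)}$. In particular, $\ov{xU}$ is $A$-invariant.
\end{enumerate}
\end{lemma}

The set $\cal R$ is $AN$-invariant and contained in $\FS$. If $[g]\in\cal R$, then $g^+$ is conical.

\subsection*{Boundary subgroups}
Let $\Delta<\Ga$ be the fundamental group of a non-torus boundary component of the compact core. It is a geometrically finite surface group. A cusp on the inner side of $\Delta\ba\H^3$ would give an essential cylinder that is not boundary-parallel. Hence the inner side corresponds to an invariant component $D$ of the domain of discontinuity of $\Delta$, with $\Delta\ba D$ compact. The other components are components of $\Omega=\widehat\C-\La$. In the language of \cite{BO} they form a maximal tree of disks, whose closure is the continuum $Q=\widehat\C-D$.

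Let $\cal Q$ be the family of all $\Ga$-translates of these continua. It consists of finitely many $\Ga$-orbits, and each component of $\Omega$ lies in a member of $\cal Q$. Each member has connected complement and has interior contained in $\Omega$. Therefore
\begin{equation}\label{eq.sep}
\text{a circle is separating if and only if it lies in no }Q\in\cal Q.
\end{equation}
Benoist and Oh \cite[\S11]{BO} proved that the members of $\cal Q$ are disjoint, and that the moduli of the annuli between them are bounded below. In Euclidean terms, there is $c\in(0,1)$ such that, in every chart,
\begin{equation}\label{eq.mod}
\dist(Q,Q')\ge c\min(\diam Q,\diam Q')\qquad\text{for }Q\ne Q'.
\end{equation}

\subsection*{The bending lamination}
We refer to \cite{EM} and \cite{Th} for the following. Each component of $\partial\hull(\La)$ is intrinsically a hyperbolic plane, bent along the lift of $\cal L$. A support plane meets $\hull(\La)$ in a leaf or in a two-dimensional \emph{face}. In the latter case we call its boundary a \emph{face circle}. The lamination $\cal L$ is compact and is a finite disjoint union of minimal components. If $\cal L$ is a multicurve, then the faces are locally finite, and each covers a finite-area surface with compact geodesic boundary. In that case, a face circle meets $\La$ exactly in the limit set of its stabilizer, which is finitely generated and non-elementary.

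\section{Recurrence away from the boundary and unipotent blowup}\label{sec.rec}

\subsection*{Admissible sets}
The following definition depends on a constant $k>1$ and a compact set $\cal K'\subset\FS$.

\begin{definition}
Let $0<\rho\le\infty$. A non-empty closed set $E\subset\R$ is \emph{$\rho$-admissible for $x\in\FM$} if, for all $s\in E$ and all real $r\in(0,\rho]$,
$$xb(s,r)\in\cal K'\quad\text{and}\quad r/k\le|s-s'|\le r\ \text{ for some }s'\in E.$$
\end{definition}

In this case $(E-s)/r$ is $\rho/r$-admissible for $xb(s,r)$, for any $s\in\R$ and $r>0$. If $0\in E$ and $r\le\rho$, then $E\cap[-r,r]$ contains three points at mutual distances comparable to $r$. By interpolation, there is $c_0=c_0(k)\in(0,1)$ with
\begin{equation}\label{eq.poly}
\max_{E\cap[-r,r]}|q|\ge c_0\max_{[-r,r]}|q|\qquad\text{whenever }\deg q\le2.
\end{equation}

\begin{proposition}\label{prop.cantor}
One can choose $k$ and $\cal K'$ so that the following holds. For every $z\in\FS$, there are $\rho>0$ and a bounded interval $I$ such that every $x$ near $z$ has a $\rho$-admissible set contained in $I$.
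\end{proposition}

\begin{proof}
Put $\lambda=3/c$. In a given chart, call $s\in\R$ \emph{good} if it is conical and lies in no $Q\in\cal Q$. Call $(s,r)\in\H^3$ \emph{clear} if every $Q$ meeting $\{w:|w-s|<r\}$ has diameter at most $\lambda r$.

\emph{Step 1. There is a compact set $\M_0\subset\M$, independent of the chart, such that for each good $s$ there are arbitrarily small $r$ with $(s,r)$ clear and lying over $\M_0$.}

Choose a small $r$ such that $(s,r)$ lies over the compact set to which conical rays return. Suppose that $(s,r)$ is not clear. Then some $Q$ satisfies $d:=\dist(s,Q)\in(0,r)$ and $\diam Q>\lambda d$. Any $Q'$ meeting $\{|w-s|<d\}$ differs from $Q$ and lies within $2d$ of it. By \eqref{eq.mod}, $\diam Q'<\lambda d$. Thus $(s,d)$ is clear.

It remains to locate $(s,d)$ in $\M$. Normalize so that $s=0$ and $d=1$. The continuum $Q$ contains points $p,p'$ with $|p|=|p-p'|=1$. Hence $\hull(Q)$ meets the closed horoball of diameter $5$ at $0$, while it avoids the open unit half-ball. The nearest point retraction of $0$ to $\hull(Q)$ is therefore at uniformly bounded distance from $(0,1)$. This retraction is continuous and equivariant, and the stabilizer of $Q$ acts cocompactly on $\widehat\C-Q$. As $\Ga\ba\cal Q$ is finite, Step 1 follows.

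\emph{Step 2. Branching.}
Let $\cal K_0$ be the compact set of frames over $\M_0$ in whose chart $(0,1)$ is clear. Let $\cal K=\cal K_0O$, where $O$ is a small compact neighborhood of $e$. In the chart of a frame in $\cal K$, no $Q$ contains $[-\lambda,\lambda]$. In particular $\cal K\subset\FS$, by \eqref{eq.sep}.

By Sierpi\'nski's theorem, a continuum has no non-trivial countable partition into closed sets. So a closed arc or circle contained in no $Q$ has uncountably many points outside $\bigcup\cal Q$. These are limit points, and all but countably many are good.

Let $J=[-2\lambda,2\lambda]$. By Step 1, for each $x\in\cal K$ there are $s_1,s_2\in[-\lambda,\lambda]$ and $r_1,r_2\le1/2$ such that $xb(s_i,r_i)\in\op{int}\cal K$ and the intervals $s_i+r_iJ\subset J$ are disjoint. The same choice works near $x$, so finitely many choices suffice for all of $\cal K$. Let $\kappa\in(0,1)$ be a lower bound for the numbers $r_i$ and for the gaps between the two intervals.

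\emph{Step 3. Iteration.}
Repeating Step 2 from $x\in\cal K$ gives a nested family of intervals $s'+r'J$ with $xb(s',r')\in\cal K$. These define a Cantor set $E_x\subset J$. For $s\in E_x$ and $r\le1$, one of the intervals containing $s$ satisfies $\kappa r\le4\lambda r'\le r$. Hence $xb(s,r)\in\cal K':=\cal KB$, for a fixed compact set $B\subset AU$. The child of this interval that does not contain $s$ has a point of $E_x$ at distance between $\kappa r'$ and $r$ from $s$. So $E_x$ is $1$-admissible, with $k=4\lambda/\kappa^2$. Note that $\cal K'\subset\FS$, because $\FS$ is $H$-invariant.

Finally, let $z\in\FS$. By \eqref{eq.sep} its chart has a good point, so $zb(s,r)\in\op{int}\cal K$ for some $s,r$. For $x$ near $z$, the set $s+rE_{xb(s,r)}$ is $r$-admissible.
\end{proof}

Fix such $k$ and $\cal K'$. Let $W$ be the set of frames having an $\infty$-admissible set that contains $0$.

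\begin{lemma}\label{lem.W}
\begin{enumerate}
\item Suppose that $E_n\ni0$ is $\rho_n$-admissible for $x_n$ and $\rho_n\to\infty$. Along a subsequence, $x_n\to x\in W$ and $E_n$ converges to an $\infty$-admissible set for $x$.
\item $W$ is a compact $A$-invariant subset of $\cal R$.
\item Every closed $U$-invariant set that meets $\cal R$ meets $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_n\in\cal K'$ for large $n$, and the defining conditions pass to local Hausdorff limits. This gives (1) and the compactness of $W$. The set $W$ is $A$-invariant and lies in $\cal K'\subset\FS$, so $W\subset\cal R$. For (3), let $xa_{t_n}\to z\in\FS$ with $t_n\to\infty$. By Proposition \ref{prop.cantor}, $x$ has $\rho e^{t_n}$-admissible sets $E_n$. Apply (1) to $xu_{s_n}$ and $E_n-s_n$, where $s_n\in E_n$.
\end{proof}

\subsection*{Unipotent blowup}
A closed set $Y$ is \emph{$U$-minimal relative to} a compact set $W'$ if it meets $W'$ and $\ov{yU}=Y$ for all $y\in Y\cap W'$. By Zorn's lemma, every closed $U$-invariant set meeting $W'$ contains such a set. We use the following form of Margulis' polynomial divergence argument, which comes from \cite{MMO2} and \cite{BO}.

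\begin{lemma}[{\cite[Lemma 9.7, Remark 9.8]{KL}}]\label{lem.blowup}
Let $Y$ be $U$-minimal relative to $W'$, and not a compact $U$-orbit. Suppose that for some $y\in Y\cap W'$ and every $r>0$, there is $s$ with $r\le|s|\le kr$ and $yu_s\in W'$. Then $YL_+\subset Y$ for a one-parameter subsemigroup $L_+<AV$.
\end{lemma}

The next lemma converts a small displacement of circles into an element of $V$.

\begin{lemma}\label{lem.drift}
Let $g_n\to g$, and let $q_n$ be the polynomial of $C_g$ in the chart of $g_n$. Suppose that $\delta_n=\|q_n\|>0$ and $q_n/\delta_n\to q$. For each $s\in\R$ there are $s_n\to s$ such that
$$\big(gb(s,\delta_n)\big)^{-1}g_nb(s_n,\delta_n)\to v_{-q(s)}.$$
If $[g]\in\FS$, then $s$ can be chosen so that, along a subsequence,
$$[g_n]b(s_n,\delta_n)\to yv_\sigma\quad\text{with }y\in W\cap\ov{[g]AU}\text{ and }\sigma\ne0.$$
\end{lemma}

\begin{proof}
Put $f_n=g^{-1}g_n$ and $f_n^{-1}(s)=s_n+i\tau_n$. This point lies on $C(q_n)$ and tends to $s$, so $\tau_n/\delta_n\to q(s)$. The element in question is the map
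$$w\mapsto\frac{f_n(s_n+\delta_nw)-f_n(s_n+i\tau_n)}{\delta_n},$$
which tends to $w-iq(s)$ because $f_n\to e$. For the last assertion, take $s$ in an admissible set for $[g]$ with $q(s)\ne0$, and apply Lemma \ref{lem.W}(1) to $[g]b(s,\delta_n)$.
\end{proof}

\section{Closed $H$-orbits and sets invariant under a semigroup}\label{sec.closed}

Call a separating circle $C$ \emph{periodic} if $\Ga C$ is closed in the space of separating circles. In that case $\Ga C$ is discrete, by Baire's theorem. Put
$$\cal P=\{[g]:C_g\text{ is periodic}\}.$$
Every $H$-orbit in $\cal P$ is closed in $\FS$.

\begin{lemma}\label{lem.periodic}
If $x=[g]\in\cal P$, then $\Ga_g$ is non-elementary. In particular, there are only countably many periodic circles. If moreover $x\in\cal R$, then $\ov{xU}=\ov{\RFP(xH)}$, and this set is $A$-invariant.
\end{lemma}

\begin{proof}
Suppose first that $x\in\cal R$, say $\gamma_nga_{t_n}\to g'$ with $\gamma_n\in\Ga$ and $[g']\in\FS$. Then $\gamma_nC_g$ is eventually constant as an oriented circle. So $\gamma_m^{-1}\gamma_n\in\Ga_g$ for large $m,n$, and $g^+$ is a conical limit point of $\Ga_g$.

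For any $x\in\cal P$, the frames of $xH$ directed toward the points of an admissible set lie in $\cal R$. Hence $\Ga_g$ has infinitely many limit points. It follows that $C_g$ passes through three fixed points of non-trivial elements of $\Ga$, which gives countability. The last assertion is Lemma \ref{lem.known}(2).
\end{proof}

\begin{lemma}\label{lem.closing}
Let $\gamma_nga_{t_n}\to g'$, where $\gamma_n\in\Ga$ and $t_n\to\infty$. Suppose that $C=C_{g'}$ is isolated in $\Ga C$ and that $\delta(\gamma_nga_{t_n},C)=O(e^{-t_n})$. Then $C_{gv}\in\Ga C$ for some $v\in V$.
\end{lemma}

\begin{proof}
By \eqref{eq.chart}, the polynomial $p_n$ of $\gamma_n^{-1}C$ in the chart of $g$ is bounded on $[-e^{t_n},e^{t_n}]$, uniformly in $n$. Hence
$$\delta(\gamma_mga_{t_m},\gamma_m\gamma_n^{-1}C)=O(e^{-t_m})\quad\text{whenever }t_n\ge t_m.$$
For a fixed large $m$, isolation gives $\gamma_m\gamma_n^{-1}C=C$, and so $p_n=p_m$. Thus $p_m$ is bounded on $\R$, and is a constant.
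\end{proof}

The proof of the next lemma uses the convergence $v^{-1}Av\to V$ as $v\to\infty$, as in \cite[Lemma 7.3]{KL}.

\begin{lemma}\label{lem.bounded}
Let $X\subsetneq\RFPM$ be closed and $U$-invariant.
\begin{enumerate}
\item $X$ contains no set $yV_+$ with $y\in\cal R$ and $V_+<V$ a one-parameter subsemigroup.
\item There is $S\ge0$ such that $|\sigma|\le S$ whenever $Yv_\sigma\subset X$ for a closed $AU$-invariant set $Y$ meeting $\cal R$.
\item If $XA_-\subset X$, then one can take $S=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.known}(1), $X$ contains no orbit $y'V$ with $y'\in W$.

For (1), let $v_{\sigma_n}\to\infty$ in $V_+$. By Lemma \ref{lem.W}(3), there are $y_n\in\ov{yU}v_{\sigma_n}\cap W$. If $yV_+\subset X$, then any accumulation point $y'$ of $y_n$ satisfies $y'V\subset X$.

For (2), suppose that $Y_nv_{\sigma_n}\subset X$ with $|\sigma_n|\to\infty$. Choose $y_n\in Y_nv_{\sigma_n}\cap W$, converging along a subsequence to $y'\in W$. Given $\tau\in\R$, take $t_n\to0$ with $(e^{t_n}-1)\sigma_n=\tau$. Then
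$$y_nv_\tau a_{t_n}=y_nv_{-\sigma_n}a_{t_n}v_{\sigma_n}\in X,$$
so again $y'V\subset X$.

For (3), apply (2) to $Yv_{e^t\sigma}=Yv_\sigma a_{-t}\subset X$ and let $t\to\infty$.
\end{proof}

\begin{proposition}\label{prop.AU}
Let $Z\subsetneq\RFPM$ be closed and $U$-invariant, with $ZA_-\subset Z$. Then $Z\cap\FS\subset\cal P$.
\end{proposition}

\begin{proof}
Let $z=[g_0]\in Z\cap\FS$. We may assume that $Z=\ov{zUA_-}$. By Proposition \ref{prop.cantor} and Lemma \ref{lem.W}(1), $Z$ meets $W$. Let $Y\subset Z$ be $U$-minimal relative to $W$. Frames in $W$ point to conical limit points, so their $U$-orbits are not compact, and Lemma \ref{lem.blowup} gives $YL_+\subset Y$.

For $\ell\in L_+$, the set $Y\ell\subset Y$ is closed, $U$-invariant, and meets $\cal R$. It therefore meets $W$ and equals $Y$. So $Y$ is invariant under the group $L$ generated by $L_+$. By Lemma \ref{lem.bounded}(1), $L\ne V$, and so $Y$ is a $V$-translate of an $AU$-invariant set. By Lemma \ref{lem.bounded}(3), $Y$ itself is $AU$-invariant, and $Yv_\sigma\not\subset Z$ for $\sigma\ne0$.

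Suppose that $g_n\to g$, with $[g_n]\in Z$ and $[g]\in Y\cap\FS$. Then $C_{g_n}=C_g$ for large $n$. Otherwise Lemma \ref{lem.drift} gives $yv_\sigma\in Z$ with $y\in Y\cap W$ and $\sigma\ne0$, whence $Yv_\sigma=\ov{yU}v_\sigma\subset Z$.

Taking $[g_n]\in zUA_-$, we see that the separating circles in the family $\{C_g:[g]\in Y\}$ are exactly those of $\Ga C_{g_0}$. This family is closed, since $YH=Y\cdot\op{PSO}(2)$ is closed. Hence $C_{g_0}$ is periodic.
\end{proof}

\begin{corollary}\label{cor.semi}
Let $y\in\cal R$ and $Y=\ov{yU}\ne\RFPM$. If $YL_+\subset Y$ for a one-parameter subsemigroup $L_+<AV$, then $y\in\cal PV$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.bounded}(1), $L_+\not\subset V$. After translating $y$ by an element of $V$, we may assume that $L_+=A_\pm$. The case of $A_-$ is Proposition \ref{prop.AU}.

Let $L_+=A_+$. The sets $Ya_t$ decrease as $t$ increases, and their intersection $Z$ is a proper, closed, $AU$-invariant subset of $\RFPM$. Write $y=[g]$, and choose $t_n\to\infty$ and $g_n=\gamma_nga_{t_n}\to g'$ with $[g']\in\FS$. Then $[g']\in Z$, so $C_{g'}$ is periodic by Proposition \ref{prop.AU}. Put $\delta_n=\delta(g_n,C_{g'})$. By Lemma \ref{lem.closing}, it suffices to show that $e^{t_n}\delta_n$ is bounded.

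Suppose that it tends to infinity along a subsequence. We have $[g_n]b(s,\delta_n)\in Ya_{t_n+\log\delta_n}$ for all $s$. So Lemma \ref{lem.drift} gives $y'v_\sigma\in Z$ with $y'\in Z\cap W$ and $\sigma\ne0$. By Proposition \ref{prop.AU} and Lemma \ref{lem.periodic}, $\ov{y'U}$ is $A$-invariant. This contradicts Lemma \ref{lem.bounded}(3).
\end{proof}

\section{The $U$-orbit closure of a recurrent frame}\label{sec.R}

The following is the main step of the classification.

\begin{proposition}\label{prop.iso}
Let $X\subsetneq\RFPM$ be closed and $U$-invariant. Suppose that $[g_n]\in X$, $t_n\to\infty$, and $g_na_{t_n}\to g'$ with $[g']\in\FS$. Then $C_{g'}$ is periodic and, along a subsequence,
$$\delta(g_na_{t_n},C_{g'})=O(e^{-t_n}).$$
\end{proposition}

\begin{proof}
Let $S$ be as in Lemma \ref{lem.bounded}(2). By Lemma \ref{lem.periodic},
\begin{equation}\label{eq.S}
y\in X\cap\cal R\ \text{ and }\ yv_\sigma\in\cal P\quad\Longrightarrow\quad|\sigma|\le S.
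\end{equation}
By Proposition \ref{prop.cantor}, $x_n=[g_n]$ has a $\rho e^{t_n}$-admissible set $E_n\subset e^{t_n}I$ for large $n$. Let $W'$ be the set of all subsequential limits of sequences $x_nu_{s_n}$ with $s_n\in E_n$. By Lemma \ref{lem.W}(1), $W'$ is a non-empty compact subset of $X\cap W$, and each of its points returns to $W'$ at all times in an $\infty$-admissible set containing $0$.

Let $Y\subset X$ be $U$-minimal relative to $W'$, and let $y\in Y\cap W'$. By Lemma \ref{lem.blowup} and Corollary \ref{cor.semi}, $yv_\sigma\in\cal P$ for some $\sigma$, and $|\sigma|\le S$ by \eqref{eq.S}. Pass to a subsequence with $x_nu_{s_n}\to y$, where $s_n\in E_n$. There are then a periodic circle $C$ and circles $C_n\in\Ga C$ whose polynomials $q_n$, in the charts of $g_nu_{s_n}$, tend to the constant $\sigma$.

We claim that, for large $n$,
\begin{equation}\label{eq.bound}
|q_n(s)|\le(S+1)/c_0\qquad\text{for }|s|\le\rho e^{t_n}.
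\end{equation}
If not, then along a subsequence there are $r_n\le\rho e^{t_n}$ with $\max_{[-r_n,r_n]}|q_n|=(S+1)/c_0$. Since $q_n\to\sigma$, we have $r_n\to\infty$. Hence $q_n'$ and $q_n''$ tend to zero uniformly on $[-r_n,r_n]$. By \eqref{eq.poly}, there are $s_n'\in(E_n-s_n)\cap[-r_n,r_n]$ with $|q_n(s_n')|\ge S+1$. Along a further subsequence, $x_nu_{s_n+s_n'}\to y'\in W'$, and $q_n(s_n'+\cdot)$ tends to a constant $\sigma'$ with $|\sigma'|\ge S+1$. The circle of $y'v_{\sigma'}$ is a limit of circles in $\Ga C$. It is separating, because $y'v_{\sigma'}\in\cal R$. Hence $y'v_{\sigma'}\in\cal P$, which contradicts \eqref{eq.S}.

Since $s_n=O(e^{t_n})$, it follows from \eqref{eq.chart} and \eqref{eq.bound} that $\delta(g_na_{t_n},C_n)=O(e^{-t_n})$. In particular, $C_n$ tends to the separating circle $C_{g'}$. As $C$ is periodic, $C_n=C_{g'}$ for large $n$.
\end{proof}

\begin{corollary}\label{cor.R}
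Every $x\in\cal R$ satisfies (3) or (4) of Theorem \ref{thm.main}.
\end{corollary}

\begin{proof}
Let $x=[g]$ and suppose that $X=\ov{xU}\ne\RFPM$. Apply Proposition \ref{prop.iso} with suitable $g_n\in\Ga g$, and then Lemma \ref{lem.closing}. We get $xv\in\cal P\cap\cal R$ for some $v\in V$. Now Lemma \ref{lem.periodic} gives (3).
\end{proof}

\section{A $U$-orbit near a boundary bent along a multicurve}\label{sec.multi}

In this section, $\cal L$ is a multicurve.

\begin{lemma}\label{lem.face}
Every face circle $C$ is isolated in $\Ga C$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the face and $P$ its plane. The distance to $\hull(\La)$ is a convex function on $P$ that vanishes exactly on $\Pi$. Since $\partial\Pi$ is compact modulo the stabilizer of $\Pi$, this function has a positive lower bound outside the unit neighborhood of $\Pi$. Thus, if $\gamma_nC\to C$, the faces $\gamma_n\Pi$ meet a fixed ball. Only finitely many faces do so.
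\end{proof}

\begin{proposition}\label{prop.multi}
Let $x=[g]\notin\cal R$, with $g^+$ conical. Then $x$ satisfies (1), (3), or (4) of Theorem \ref{thm.main}.
\end{proposition}

\begin{proof}
The statement is unchanged when $x$ is translated by $N$. So we may assume that $g^-\in\La$, and also that $X=\ov{xU}\ne\RFPM$. If some $C_{gv}$ is a face circle, then $g^+$ is a non-parabolic limit point of the finitely generated group $\Ga_{gv}$, and (3) follows from Lemma \ref{lem.known}(2).

The frames $xa_t$ have accumulation points as $t\to\infty$. Each of them is tangent to a support plane, and its geodesic lies in $\hull(\La)$.

\emph{Case 1: all of these geodesics are leaves.}
The frames tangent to $\cal L$ form a compact set. So the ray of $x$ eventually stays in any given neighborhood of $\cal L$, and $g^+$ is an endpoint of a leaf. Translating by $N$ again, we may assume that the geodesic of $g$ is this leaf. Then $\La_x-\{\infty\}$ lies in a closed wedge with vertex $0$ and angle less than $\pi$, whose sides lie on face circles. The orbit $xA$ is periodic, so $x\notin\FS$. Hence either $\R$ contains a side of the wedge and $C_g$ is a face circle, or $\R$ meets the wedge only at $0$. In the latter case, the distance from $(s,1)$ to $\hull(\La_x)$ tends to infinity with $|s|$, and $xU$ is closed.

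\emph{Case 2: $g_n=\gamma_nga_{t_n}\to g'$ with $t_n\to\infty$, and the geodesic of $g'$ is not a leaf.}
Then $C_{g'}$ is a face circle. In the chart of $g'$, the limit set meets both $(-\infty,0)$ and $(0,\infty)$. We assume that it lies in $\{\Im z\le0\}$, the other case being symmetric.

Let $q_n(s)=\alpha_ns^2+\beta_ns+\sigma_n$ be the polynomial of $C_{g'}$ in the chart of $g_n$, and let $\delta_n=\|q_n\|$. By Lemmas \ref{lem.closing} and \ref{lem.face}, it suffices to show that $e^{t_n}\delta_n$ is bounded. Suppose instead that, along a subsequence, $e^{t_n}\delta_n\to\infty$ and $q_n/\delta_n\to q$.

In the chart of $g_n$, the limit set lies on or below $C(q_n)$ and contains $0$ and $\infty$. Therefore $\alpha_n,\sigma_n\ge0$. Since $q\neq0$, it follows that $q>0$ on one of the two half-lines. So $q(s)>0$ at some fixed point $s$ of a hyperbolic element of $\Ga_{g'}$. Along a subsequence, $[g']b(s,\delta_n)$ converges to a frame $y\in[g']H$ on the axis of this element, and $\La_y$ lies in $\{\Im z\le0\}$.

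Let $Z$ be the set of limits of sequences $x_ma_{t}$, with $x_m\in X$ and $t=t(m)\to\infty$. It is closed and $AU$-invariant. By Lemma \ref{lem.drift}, $yv_{-q(s)}\in Z$. By Lemma \ref{lem.known}(2), $\ov{yU}$ is $A$-invariant. Hence $yv_{-\tau}\in Z$ for all $\tau>0$. For small $\tau$ these frames lie in $\FS$, so their circles are periodic by Proposition \ref{prop.iso}. This contradicts the countability in Lemma \ref{lem.periodic}.
\end{proof}

\section{$U$-orbits along a non-closed leaf}\label{sec.irr}

In this section, $\cal L_0$ is a minimal component of $\cal L$ that is not a closed geodesic. It has no atoms and no isolated leaves, and it has finitely many boundary leaves. Each lifted leaf lies in a unique support plane. So each unit vector tangent to a lifted leaf determines a unique frame in whose chart $\La$ lies in $\{\Im z\le0\}$, and this frame varies continuously. We call these frames \emph{leaf frames}. We work in one component of $\partial\hull(\La)$, and write $d$ for the distance in its intrinsic unit tangent bundle.

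\subsection*{Faces crossing a transversal}
Let $g,g'$ be leaf frames, and let $\mu$ be the bending measure of the leaves between them. As $d(g,g')\to0$, the polynomial of $C_{g'}$ in the chart of $g$ is
\begin{equation}\label{eq.bend}
\mp\mu s+o(\mu),
\end{equation}
with the upper sign if $g'$ is on the side of the positive reals. Indeed, one support plane is carried to the other by the bending cocycle \cite{EM}. This is a limit of products of rotations of total angle $\mu$ about the intermediate leaves, and these leaves tend uniformly to the geodesic $(0,\infty)$.

Fix a short geodesic transversal $\tau$ that meets only leaves over $\cal L_0$ and has positive bending measure. Let $\cal T\subset G$ be the set of leaf frames based on $\tau$ and pointing to one chosen side. The bending measure along $\tau$ defines a continuous monotone map $\vartheta$ from $\cal T$ onto an interval. We let it increase toward the negative reals of the charts. It is injective except on the countably many boundary leaves.

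The forward endpoints of $\cal T$ form a null set in the intrinsic circle at infinity \cite{BS}. The gaps of this set correspond to the faces $\Pi_1,\Pi_2,\ldots$ whose two sides through $\tau$ have distinct forward endpoints. Since $\tau$ is short, these two sides share their backward endpoint. Let $g_j\in\cal T$ be the frame on the side that has $\Pi_j$ toward its positive reals. In the chart of $g_j$, the two sides are $(0,\infty)$ and $(0,R_j)$ for some $R_j\ge1$, and
\begin{equation}\label{eq.central}
\La_{[g_j]}\cap\R\subset\{0\}\cup[R_j,\infty).
\end{equation}
Put $\theta_j=\vartheta(g_j)$. These numbers are distinct. They are also dense in $\vartheta(\cal T)$, because only finitely many leaves share an endpoint.

The \emph{central frames} $[g_j]a_{\log R_j}$ form a finite set, with at most one on each oriented boundary leaf. Successive visits of a leaf to the image of $\tau$ are a definite time apart. Hence boundedly many $R_j$ lie in any interval $[R,2R]$, and
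\begin{equation}\label{eq.sum}
\sum_{R_j\ge R}R_j^{-1}\le c_1/R.
\end{equation}
Seen from $\tau$, the gap of $\Pi_j$ has length comparable to $R_j^{-1}$. The distance between two forward endpoints is the sum of the gaps between them. Thus, for $g,g'\in\cal T$ and $t\ge0$,
\begin{equation}\label{eq.travel}
d(ga_t,g'a_t)\le c_2\Big(d(g,g')+e^t\sum_{\Pi_i\text{ between }g,\,g'}R_i^{-1}\Big).
\end{equation}

\begin{lemma}\label{lem.gap}
For each $B\ge1$ there is $\eta>0$ with the following property. Suppose that $i\ne j$, that $R_j/2\le R_i\le BR_j$, and that $R_l\ge R_j/2$ for every $\Pi_l$ between $\Pi_i$ and $\Pi_j$. Then $|\theta_i-\theta_j|\ge\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq.sum} and \eqref{eq.travel}, the frames $g_ia_{\log R_i}$ and $g_ja_{\log R_j}$ are a bounded distance apart. So there are finitely many such pairs $(\Pi_i,\Pi_j)$ modulo $\Ga$. The positive number $|\theta_i-\theta_j|$ is the measure of the leaves separating the two faces, and depends only on the $\Ga$-orbit of the pair.
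\end{proof}

\subsection*{Prescribing the order of approximation}

\begin{lemma}\label{lem.theta}
Let $\Phi\subset[1,2]$ be non-empty and compact. There are an interior point $\theta\in\vartheta(\cal T)$, which is not the parameter of a boundary leaf, and indices $j_n$ with $R_{j_{n+1}}/R_{j_n}\to\infty$, such that:
\begin{enumerate}
\item the sequence $R_{j_n}(\theta-\theta_{j_n})$ is bounded and has accumulation set $\Phi$;
\item $R_i|\theta-\theta_i|\to\infty$ as $i\to\infty$ outside $\{j_n\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an interior point $\theta$ \emph{free} if it is not the parameter of a boundary leaf and $R_i|\theta-\theta_i|\to\infty$. By \eqref{eq.sum} and the Borel--Cantelli lemma, almost every point is free.

Let $\theta$ be free, $K\ge1$, $h\in[1,2]$, and $0<\varepsilon<1$. We claim that there are a free $\theta'$ arbitrarily close to $\theta$, and $j$ with $R_j$ arbitrarily large, such that $|R_j(\theta'-\theta_j)-h|<\varepsilon$ and
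\begin{equation}\label{eq.keep}
R_i|\theta-\theta_i|>K\ \Longrightarrow\ R_i|\theta'-\theta_i|>K\qquad\text{for all }i\ne j.
\end{equation}

Fix $R$ such that $R_i|\theta-\theta_i|>10K$ whenever $R_i>R$, and fix $B>1+2Kc_1/\varepsilon$. Take $\theta_m$ close to $\theta$. Among the indices with $R_j>R$ and $R_j|\theta_m-\theta_j|\le10K$, which include $m$, choose $j$ with $R_j$ least. As $\theta_m\to\theta$, we have $R_j\to\infty$ and $\theta_j\to\theta$.

By minimality, $|\theta_i-\theta_j|>5K/R_i$ whenever $R<R_i\le R_j/2$. So, when $\theta_m$ is close enough to $\theta$, no $\theta_i$ with $R_i\le R_j/2$ lies within $10K/R_j$ of $\theta_j$. By Lemma \ref{lem.gap}, the same then holds for all $i\ne j$ with $R_i\le BR_j$. Hence
$$|\theta_i-\theta_j|>\max(5K/R_i,\,10K/R_j)\qquad\text{if }i\ne j\text{ and }R<R_i\le BR_j.$$
Thus \eqref{eq.keep} holds for these $i$ at every $\theta'$ in the interval $\theta_j+(h-\varepsilon,h+\varepsilon)/R_j$. For the finitely many $i$ with $R_i\le R$, it holds by continuity. By \eqref{eq.sum}, the indices with $R_i>BR_j$ exclude a set of measure at most $2Kc_1/(BR_j)$, which is less than the length of the interval. This proves the claim.

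Now choose $h_n\in\Phi$ with accumulation set $\Phi$. Apply the claim repeatedly, with $(K,h,\varepsilon)=(n,h_n,1/n)$ for $n\ge4$, obtaining indices $j_n$ with $R_{j_n}>nR_{j_{n-1}}$. Before step $n$, only finitely many of the numbers $R_i(\theta-\theta_i)$ have absolute value at most $n$. We move $\theta$ so little that each of them changes by less than $2^{-n}$. The others, except the one with $i=j_n$, stay larger than $n$ in absolute value. If the steps decrease fast enough, the limit is an interior point that avoids the countably many parameters of boundary leaves. It satisfies (1) and (2).
\end{proof}

Fix $\Phi$ and such a $\theta$. Let $g\in\cal T$ be the unique frame with $\vartheta(g)=\theta$, and put $x=[g]$. Note that $g'\to g$ whenever $\vartheta(g')\to\theta$. Call the indices $j_n$ \emph{special}.

\begin{lemma}\label{lem.return}
\begin{enumerate}
\item As $j\to\infty$ through special indices,
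$$d(ga_{\log R_j},g_ja_{\log R_j})\to0.$$
If also $R_j(\theta-\theta_j)\to h$, then the polynomial $q_j$ of the circle of $\Pi_j$ in the chart of $g$ satisfies $q_j(R_js)\to-hs$.
\item Suppose that $w_n\in\La_x-\{\infty\}$, $|w_n|\to\infty$, and $\Im w_n$ is bounded. Along a subsequence, there are special indices $i_n\to\infty$ such that $w_n/R_{i_n}$ converges to a point of $[1,\infty)$. If all the faces $\Pi_j$ are ideal triangles, this point is $1$.
\item $\limsup\Im w\le-1$ as $w\to\infty$ in $\La_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A face $\Pi_i$ between $g_j$ and $g$ has $i\neq j$ and $|\theta-\theta_i|\le3/R_j$. By Lemma \ref{lem.theta}, $R_i/R_j\to\infty$ uniformly over these faces. So \eqref{eq.sum} and \eqref{eq.travel} give the first assertion. The second follows from \eqref{eq.bend} and \eqref{eq.chart}.

(2) Let $\Im w_n\ge-K$ with $K>0$, and consider the faces with $|\theta_i-\theta|\le2K/|w_n|$. For large $n$ they satisfy $R_i\ge|w_n|/(3K)$, since $\liminf R_i|\theta-\theta_i|\ge1$.

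Suppose that $R_i/|w_n|\to\infty$ uniformly over these faces. By \eqref{eq.sum} and \eqref{eq.travel}, frames of $\cal T$ with parameters $\theta\pm2K/|w_n|$ are $o(1)$-close to $g$ after flowing for time $\log|w_n|$. By \eqref{eq.bend}, their circles have polynomials $p_n^\pm$ in the chart of $g$ with $p_n^\pm(|w_n|s)\to\pm2Ks$. The point $w_n$ lies on or below both circles. So $\Im w_n\le-2K+o(1)$, a contradiction.

Hence, along a subsequence, one of these faces has $R_{i_n}$ comparable to $|w_n|$. Then $R_{i_n}|\theta-\theta_{i_n}|$ is bounded, so $i_n$ is special for large $n$. By (1), every accumulation point of $w_n/R_{i_n}$ is a non-zero real limit point in the chart of a central frame. The assertion follows from \eqref{eq.central}.

(3) For a sequence as in (2), $w_n$ lies on or below $C(q_{i_n})$. Now apply (1), noting that $h\ge1$.
\end{proof}

\subsection*{The orbit closure}

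\begin{proposition}\label{prop.fail}
The horocycle $\chi=\pi(xU)$ is not closed, and near $\pi(x)$ its closure is a finite union of arcs.
\end{proposition}

\begin{proof}
Let $\omega$ be the set of accumulation points of $xu_s$ as $|s|\to\infty$. It is closed and $U$-invariant. By Lemma \ref{lem.return}(3), $\La_y$ lies in $\{\Im z\le-1\}$ for every $y\in\omega$. So $\pi(\omega)$ is disjoint from $\core(\M)$. Since $\pi(x)\in\core(\M)$, the second assertion follows.

Let $j$ be special. By Lemma \ref{lem.return}(1), in the chart of $g$ one side of $\Pi_j$ joins a point of size $o(R_j)$ to a point $p_j$, where $p_j/R_j\to1$ and $\Im p_j$ is bounded. So $(\Re p_j,1)$ stays at a bounded distance from this side, which is a leaf. As $\cal L_0$ is compact, $\omega\ne\emptyset$. Thus $\ov\chi$ contains a horocycle disjoint from the core, and hence distinct from $\chi$. Distinct horocycles meet in a countable set, so $\ov\chi\ne\chi$.
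\end{proof}

For $T\subset\R$, write $V_T=\{v_\sigma:\sigma\in T\}$.

\begin{proposition}\label{prop.semigroup}
Suppose that $\Ga$ has finite index in a Kleinian group $\Ga'$, and that each $\Pi_j$ is an ideal triangle preserved by a rotation of order three in $\Ga'$. Let $x'=\Ga'g$, and let $\Sigma$ be the additive semigroup generated by $\Phi\cup\{0\}$. Then
$$\ov{x'U}=x'UV_\Sigma\quad\text{in }\Ga'\ba G.$$
\end{proposition}

\begin{proof}
Put $X=\ov{x'U}$ and work in the chart of $g$. Let $j\to\infty$ through special indices with $R_j(\theta-\theta_j)\to h$. After division by $R_j$, the vertices of $\Pi_j$ tend to $0,1,\infty$. So one of the rotations $\gamma_j\in g^{-1}\Ga'g$ of $\Pi_j$ satisfies
$$\gamma_j(R_jz)/R_j\to1-1/z.$$
The limit map sends $1$ to $0$ with derivative $1$.

Let $s_j\in\R$ with $s_j/R_j\to1$. By Lemma \ref{lem.return}(1), the circle $C(q_j)$ contains a point $\zeta_j=s_j-ih+o(1)$. Its image $\gamma_j\zeta_j$ lies on the same circle and has size $o(R_j)$. So $\gamma_j\zeta_j=s_j'+o(1)$ with $s_j'\in\R$. Moreover, $\gamma_j(\zeta_j+w)-\gamma_j(\zeta_j)\to w$. Therefore
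\begin{equation}\label{eq.rot}
x'u_{s_j}v_{-h}=x'u_{s_j'}\epsilon_j\quad\text{with }\epsilon_j\to e\text{ in }G.
\end{equation}

We can arrange that $s_j'=0$, by taking for $\zeta_j$ the preimage of the point of $C(q_j)$ nearest to $0$. Hence $x'v_h\in X$ for every $h\in\Phi$, and $XV_\Phi\subset X$. This gives $x'UV_\Sigma\subset X$.

Conversely, let $x'u_{s_n}\to y$ with $|s_n|\to\infty$. Since $\La_x-s_n\to\La_y$, there are $w_n\in\La_x$ at bounded distance from $s_n$. By Lemma \ref{lem.return}(2) and \eqref{eq.rot}, $yv_{-h}\in X$ for some $h\in\Phi$. Thus $X=x'U\cup XV_\Phi$. By iteration, a point $y\in X-x'UV_\Sigma$ would lie in $XV_{[m,\infty)}$ for every $m$. Then $\La_y$ would lie in $\{\Im z\le-m\}$ for every $m$, which is impossible.
\end{proof}

\section{The classification and its failure}\label{sec.fin}

\subsection*{Proof of Theorem \ref{thm.main}}
If $g^+\notin\La$, then $xU$ is closed. If $g^+$ is parabolic, then $U$ acts on $xN$ as a linear flow on a torus or on a properly embedded cylinder, so (1) or (2) holds. If $g^+$ is conical, apply Corollary \ref{cor.R} or Proposition \ref{prop.multi}. \qed

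\subsection*{Proof of Theorem \ref{thm.mnfd}}
Suppose that $\cal L$ is a multicurve. The four cases of Theorem \ref{thm.main} project to those of Theorem \ref{thm.mnfd} under the proper map $\pi$. For (3), note that a single $AU$-orbit in $xvH$, translated by $v^{-1}$, projects onto the whole surface $\pi(xvHv^{-1})$, which is parallel to $P=\pi(xvH)$.

If $\cal L$ is not a multicurve, the horocycle of Proposition \ref{prop.fail} satisfies none of (1)--(4). \qed

\subsection*{Proof of Theorem \ref{thm.fractal}}
We first construct groups as in Proposition \ref{prop.semigroup}, using a reflection orbifold of the kind considered in \cite{Zh}. Take the simple polyhedron with a quadrilateral top, a quadrilateral bottom, and two rings of four pentagons between them. Assign the angle $\pi/3$ to the eight edges that separate two pentagons of the same ring, and $\pi/2$ to all other edges. The angle sum at each vertex is $4\pi/3$. There are no prismatic 3-circuits, and the only prismatic 4-circuits are the two rings, each with angle sum $4\pi/3$. By Andreev's theorem \cite{An}, there is a compact hyperbolic polyhedron with these angles.

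Let $\Ga_0'$ be the orientation-preserving subgroup of the group generated by the reflections in all faces except the top. The top is orthogonal to its neighbors. So the convex core of $\Ga_0'$ is compact, and its boundary is a totally geodesic sphere with four cone points of order $3$. A torsion-free subgroup $\Ga_0<\Ga_0'$ of finite index is convex cocompact and has a round Sierpi\'nski limit set.

The quasiconformal deformations of $\Ga_0'$ are parametrized by the Teichm\"uller space of this cone sphere, which is homeomorphic to $\R^2$. Each gives a pair $\Ga<\Ga'$, with $\Ga$ convex cocompact and acylindrical. A non-zero measured lamination on the cone sphere is determined by a slope and a weight. For a rational slope it is a closed curve. For an irrational slope it is minimal, and its complement consists of four monogons, each containing one cone point. These monogons lift to ideal triangles preserved by rotations of order three.

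The bending lamination varies continuously with the deformation \cite{KS}. By Mostow rigidity applied to the double, it vanishes only at $\Ga_0'$. Suppose that its slope were rational on a punctured disk around $\Ga_0'$. The slope would then be constant there. A weighted multicurve is the bending lamination of at most one marked convex cocompact structure \cite{BoO}. So the weight would be a continuous injection of a punctured disk into $\R$, which is impossible. Thus irrational slopes occur arbitrarily close to $\Ga_0'$.

Fix such a pair $\Ga<\Ga'$ and let $\M=\Ga\ba\H^3$. The finite covering $\M\to\Ga'\ba\H^3$ is a closed map and preserves Hausdorff dimension. By Proposition \ref{prop.semigroup}, the horocycle $\chi$ associated with $\Phi$ satisfies
$$\dim_H\ov\chi=\dim_H(\R\times\Sigma)=1+\dim_H\Sigma.$$

It remains to realize each $\alpha\in[0,1]$ as $\dim_H\Sigma$. For $\alpha=0$ take $\Phi=\{1\}$, and for $\alpha=1$ take $\Phi=[1,2]$. Otherwise we use a standard digit construction. Let $\cal J$ be the set of integers in $\bigcup_m(m!,\alpha(m+1)!]$, and let
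$$\Phi=\Big\{1+\sum_{i\in\cal J}\epsilon_i2^{-i}:\epsilon_i\in\{0,1\}\Big\}.$$
The dimension of $\Phi$ is the lower density of $\cal J$, which is $\alpha$. For fixed $l$ and large $m$, the $l$-fold sum of $\Phi$ is covered by $O(2^{\alpha m!})$ intervals of length $l\,2^{-m!}$, so it has dimension at most $\alpha$. Hence $\dim_H\Sigma=\alpha$. \qed

\end{document}
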